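\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{mtheorem}{Theorem}
\newtheorem*{theoremone}{Theorem 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Lie}{\mathcal{L}}

\title{Global rigidity in Poisson geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This paper contains three results on deformations of Poisson structures on closed manifolds. They concern a $C^1$-open class of Poisson structures, defined by a dynamical condition, which we call \emph{expanding}. Theorem 1 is a Hodge decomposition: although the Poisson complex of an expanding structure is in general not elliptic, its cohomology is finite dimensional and it has tame homotopy operators. The proof is microlocal. Theorem 2 is a global normal form result, proven with the Nash--Moser theorem: up to diffeomorphism, all nearby Poisson structures lie in one finite dimensional family, parameterized by the second Poisson cohomology. Theorem 3 is the main application: \emph{rigid closed Poisson manifolds exist}. They exist in every dimension other than two and in every rank, on homology spheres, and among the structures that are symplectic on an open dense set.

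\medskip
\noindent\underline{\textbf{The rigidity problem}}
\medskip

Let $M$ be a closed connected manifold. A Poisson structure on $M$ is a bivector field $\pi$ with $[\pi,\pi]=0$. Its Poisson cohomology $H^\bullet_\pi(M)$ is the cohomology of $d_\pi=[\pi,\cdot]$ on the space $\X^\bullet(M)$ of smooth multivector fields, and $H^2_\pi(M)$ is the formal tangent space at $\pi$ to the space of Poisson structures modulo diffeomorphisms. We call $\pi$ \textbf{rigid} if, for some $p$, every Poisson structure that is sufficiently $C^p$-close to $\pi$ is isomorphic to $\pi$.

Crainic and Fernandes \cite[Sections 1 and 4]{CF} asked for a Poisson version of Moser's stability theorem, and whether $H^2_\pi(M)=0$ implies rigidity. Two kinds of results bear on these questions.

\smallskip
\textbf{Local rigidity.} Extending Conn's linearization theorem \cite{Conn}, M\u{a}rcu\c{t} proved rigidity around compact Poisson submanifolds when $T^*M$ integrates to a Hausdorff Lie groupoid whose source fibers are compact with $H^2=0$ \cite[Theorem 4]{Mar}. He also showed that a closed manifold satisfying this hypothesis has dimension at most one \cite[Section 6.2.1]{Mar}. The obstruction is rescaling. A rigid structure $\pi$ is isomorphic to $c\pi$ for all $c$ near $1$, and this conflicts with the compactness of the groupoid.

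\smallskip
\textbf{Moduli spaces.} A neighborhood in the moduli space has been described for symplectic structures (Moser), for generic structures on surfaces \cite{Rad}, for log-symplectic structures \cite{MO}, and for the Lie--Poisson spheres \cite[Theorem 5]{Mar}. Each description uses the special geometry of its case, and none of these structures is rigid. The elliptic theory behind Kuranishi's theorem for complex manifolds \cite{Kur} is unavailable, because the symbol of $d_\pi$ vanishes on all covectors conormal to the symplectic leaves.

\smallskip
We know of no example in the literature of a closed Poisson manifold of dimension at least two that is rigid, or that has $H^2_\pi(M)=0$.

\medskip
\noindent\underline{\textbf{The main results of this paper}}
\medskip

We replace compactness of the groupoid by a condition of the opposite nature. For a one-form $\theta$, the flow of the vector field $\pi^\sharp\theta=\pi(\theta,\cdot)$ preserves the symplectic leaves. Hence it acts on their conormal spaces, whose union is $\ker\pi^\sharp\subset T^*M$.

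\begin{definition}
A Poisson structure $\pi$ on a closed manifold is \textbf{expanding} if there are a one-form $\theta$ and a Riemannian metric such that the time-one flow $\varphi$ of $\pi^\sharp\theta$ satisfies
\[|\varphi^*\xi|>|\xi|\qquad\text{for all nonzero }\xi\in\ker\pi^\sharp.\]
\end{definition}

The rank of $\pi$ need not be constant, and nothing is assumed about the behavior of the flow along the leaves. For symplectic structures the condition is empty.

\medskip
\textbf{Theorem 1: The Hodge decomposition}

\begin{mtheorem}\label{T1}
The Poisson cohomology of a closed expanding Poisson manifold is finite dimensional. Moreover, there are a tame linear operator $h$ and a tame projection $P$ of finite rank on $\X^\bullet(M)$ such that
\[d_\pi h+h\,d_\pi=\Id-P,\qquad d_\pi P=P\,d_\pi=0.\]
\end{mtheorem}

We prove this for Lie algebroid cohomology with coefficients, so it also applies to foliations. The mechanism can be seen in the identity $\partial_y^k(y\partial_y)=(y\partial_y+k)\partial_y^k$: an expanding vector field acts as a positive operator on Sobolev spaces of high order. In our situation this positivity holds near the conormal directions, and in all other directions the complex is elliptic. We combine the two facts in a single pseudodifferential codifferential of square zero.

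\medskip
\textbf{Theorem 2: The finite dimensional normal form}

\begin{mtheorem}\label{T2}
Let $(M,\pi)$ be a closed expanding Poisson manifold. There are an open neighborhood $O\subset H^2_\pi(M)$ of $0$, a smooth family of bivector fields $\{\pi_\alpha\}_{\alpha\in O}$ with $\pi_0=\pi$, and a smooth map $\kappa:O\to H^3_\pi(M)$, with the following properties.
\begin{enumerate}[(a)]
\item For all $\alpha\in H^2_\pi(M)$, the derivative $\frac{d}{dt}\big|_{t=0}\pi_{t\alpha}$ is a cocycle representing $\alpha$.
\item The bivector $\pi_\alpha$ is Poisson if and only if $\kappa(\alpha)=0$, and $\kappa(\alpha)=\frac12[\alpha,\alpha]+O(|\alpha|^3)$.
\item For some $p$ there are a $C^p$-open neighborhood $\mathcal{W}\subset\X^2(M)$ of $\pi$ and smooth maps $\sigma\mapsto\varphi_\sigma\in\Diff(M)$ and $\sigma\mapsto\alpha(\sigma)\in O$ on $\mathcal W$, with $\varphi_\pi=\Id$ and $\alpha(\pi)=0$, such that
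\[\varphi_\sigma^*\sigma=\pi_{\alpha(\sigma)}\qquad\text{for every Poisson structure }\sigma\in\mathcal{W}.\]
\end{enumerate}
In particular, if $H^2_\pi(M)=0$ then $\pi$ is rigid.
\end{mtheorem}

This answers the rigidity question of \cite{CF} for expanding structures; without that hypothesis we leave it open. The theorem also gives a local stability statement of Moser type: two Poisson structures in $\mathcal W$ with the same class $\alpha(\sigma)\in H^2_\pi(M)$ are isomorphic.

\medskip
\textbf{Theorem 3: Existence of rigid Poisson manifolds}

\begin{mtheorem}\label{T3}
Rigid closed Poisson manifolds exist in every dimension except two. More precisely, each of the following manifolds carries an expanding Poisson structure with $H^2_\pi=0$, which is therefore rigid.
\begin{enumerate}[(a)]
\item For all $n\geq2$ and $r\geq1$, a nilmanifold bundle over the circle of dimension $n(2r-1)+1$. Here $\pi$ is regular of rank $2r$, and $H^\bullet_\pi\cong H^\bullet(S^1)$.
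\item The quotient $N=\Gamma\backslash \mathrm{PSL}_2(\R)$ by any cocompact triangle group, for instance the Brieskorn homology sphere $\Sigma(2,3,7)$. Here $\pi$ is regular of rank two.
\item The four-manifold $N\times S^1$, with $N$ as in (b). Here $\pi$ has rank two along one hypersurface $N\times\{\mathrm{pt}\}$, and is symplectic on its complement.
\end{enumerate}
On a closed surface, no Poisson structure is rigid and none has $H^2_\pi=0$.
\end{mtheorem}

\noindent\underline{\textbf{Some related results}}
\medskip

\textbf{Rigid foliations.} The foliations in Theorem 3 (a) and (b) are of a classical kind. Rigidity of foliations on hyperbolic torus bundles is due to Ghys and Sergiescu \cite{GS} and to El Kacimi Alaoui and Nicolau \cite{EN}; see \cite{GZ} for other known rigid foliations. For quotients of $\mathrm{PSL}_2(\R)$, the deformations of the weak stable foliation were determined by Ghys \cite{Gh}. Its cohomology, for torsion-free lattices, was computed by Matsumoto and Mitsumatsu \cite{MM} and by Maruhashi and Tsutaya \cite{MT}. Together with a leafwise Moser argument, these works offer another route to our three-dimensional examples. They rely on homogeneity or on codimension one, and do not apply to Theorems 1, 2 and 3 (c). For codimension one foliations of three-manifolds, our dynamical condition was studied by Asaoka \cite{As}. A Hodge theorem for the reduced leafwise cohomology, which is often infinite dimensional, is known for Riemannian foliations \cite{AK}.

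\textbf{Generically symplectic structures.} The open leaf in Theorem 3 (c) is a Liouville manifold with two convex ends, of the type found by McDuff \cite{McD} and Mitsumatsu \cite{Mit}. Other generically symplectic Poisson structures with higher order degeneracy, some of them built from the cat map, appear in recent work of Bischoff and Witte \cite{BW}.

\textbf{The analysis.} Our main inequality uses the commutator method for positive systems of Moser \cite{Mos} and of Kohn and Nirenberg \cite{KN}. The idea of adding an absorbing term away from the dynamically relevant covectors comes from the microlocal study of Anosov flows \cite{FS,DZ}. Fredholm complexes on anisotropic spaces are obtained for abelian Anosov actions in \cite{BGHW}. The scheme of the proof of Theorem 2 is Kuranishi's; a Nash--Moser treatment of his theorem is given in \cite{CP}.

\section{Preliminaries}

\subsection{Expanding Lie algebroids}

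Let $A$ be a Lie algebroid over the closed manifold $M$, with anchor $\rho:A\to TM$, and put
\[\Sigma:=\ker(\rho^*:T^*M\to A^*).\]
For $a\in\Gamma(A)$, the flow $\varphi_t$ of $Z:=\rho(a)$ is covered by automorphisms of $A$, so it preserves $\Sigma$. We call $A$ \textbf{expanding} if $a$ and a Riemannian metric can be chosen such that $|\varphi_1^*\xi|>|\xi|$ for all nonzero $\xi\in\Sigma$. For the cotangent algebroid of a Poisson manifold this is the definition given above. A foliation $\F$ is called expanding if $T\F$ is. A regular Poisson structure is expanding if and only if its foliation is.

We view a metric on $T^*M$ as a contravariant symmetric tensor $G$, and write $G(\xi)$ for $G(\xi,\xi)$.

\begin{lemma}\label{L:inf}
The algebroid $A$ is expanding if and only if there are $a\in\Gamma(A)$ and a metric $G$ on $T^*M$ such that $Z=\rho(a)$ satisfies
\begin{equation}\label{E:exp}
(\Lie_ZG)(\xi)<0\qquad\text{for all nonzero }\xi\in\Sigma.
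\end{equation}
If \eqref{E:exp} holds, then $a(x)\neq0$ at every point $x$ with $\Sigma_x\neq0$.
\end{lemma}

\begin{proof}
For every metric $G$ we have $\frac{d}{dt}G(\varphi_t^*\xi)=-(\Lie_ZG)(\varphi_t^*\xi)$. Since $\Sigma$ is invariant, \eqref{E:exp} implies expansion. Conversely, the metric $G(\xi):=\int_0^1|\varphi_t^*\xi|^2dt$ satisfies $-(\Lie_ZG)(\xi)=|\varphi_1^*\xi|^2-|\xi|^2$.

If $a(x)=0$, write locally $a=\sum f_ja_j$ with $f_j(x)=0$. Then $(\Lie_ZG)(\xi)=-2\sum\xi(\rho a_j)\,G(df_j,\xi)$ for $\xi\in T^*_xM$. This vanishes on $\Sigma_x$, so $\Sigma_x=0$.
\end{proof}

\begin{corollary}
The expanding Poisson structures form a $C^1$-open set in the space of Poisson structures.
\end{corollary}

\begin{proof}
Let $\theta$ and $G$ satisfy \eqref{E:exp} for $\pi$, and let $\pi_j\to\pi$ in $C^1$. If the same $\theta$ and $G$ violated \eqref{E:exp} at unit covectors $\xi_j\in\ker\pi_j^\sharp$ for infinitely many $j$, then a limit point of the $\xi_j$ would violate it for $\pi$.
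\end{proof}

Finite dimensionality of the Poisson cohomology is not an open condition by itself. A constant bivector on $T^3$ with Diophantine kernel has finite dimensional cohomology, but it is a limit of constant bivectors with compact leaves, which have infinitely many independent Casimir functions over $\R$.

\subsection{Examples}

The following are immediate from the definition and from \eqref{E:exp}.
\begin{itemize}
\item Symplectic structures are expanding, and so are products of expanding Poisson structures.
\item The condition involves only a neighborhood of the set where $\pi$ is degenerate. So it survives any symplectic surgery on a compact part of an open leaf, such as blowing up a point.
\item Let $\Gamma$ be a cocompact lattice in a Lie group $\mathsf{G}$. Let $\mathfrak h\subset\mathfrak g$ be a subalgebra containing an element whose action on $\mathfrak g/\mathfrak h$ has only eigenvalues with negative real part. Then the foliation of $\Gamma\backslash \mathsf{G}$ defined by $\mathfrak h$ is expanding, and any leafwise symplectic form gives an expanding Poisson structure. An example is the Frobenius subalgebra $\mathfrak{gl}_{n-1}(\R)\ltimes\R^{n-1}\subset\mathfrak{sl}_n(\R)$.
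\end{itemize}

\subsection{The tame category}\label{S:tame}

We use the terminology of \cite{Ham}. The space of sections of a vector bundle over $M$ is a tame Fr\'echet space, and the $C^k$-norms and the Sobolev norms define the same tame structure on it. The image of a tame linear projection of a tame space is a tame space. The group $\Diff(M)$ is a tame Lie group, and its action on tensor fields is smooth tame. We need three results from \cite{Ham}.
\begin{enumerate}[(H1)]
\item (Theorem II.3.1.1.) If a smooth tame family of linear maps is invertible, and the family of inverses is continuous and satisfies tame estimates, then the family of inverses is smooth tame.
\item (Theorem III.1.1.1.) Let $\Phi$ be a smooth tame map between open subsets of tame spaces. If $D\Phi$ is invertible at every point, with a smooth tame family of inverses, then $\Phi$ is locally invertible with smooth tame local inverses.
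\item (Theorem III.1.1.3.) If $D\Phi$ only has a smooth tame family of right inverses, then $\Phi$ has a smooth tame local right inverse through every point of its domain.
\end{enumerate}

\section{The Hodge decomposition}

\subsection{Full statement of Theorem 1}

\begin{theoremone}[complete version]
Let $A$ be an expanding Lie algebroid over a closed manifold, and let $V$ be a representation of $A$. Then $H^\bullet(A,V)$ is finite dimensional. On the complex $(\Omega^\bullet(A,V),d)$ there are a tame linear operator $h$ of degree $-1$ and a tame projection $P$ of degree $0$ and finite rank such that
\[dh+hd=\Id-P,\qquad dP=Pd=0.\]
If the anchor is nowhere surjective, then $\sum_k(-1)^k\dim H^k(A,V)=0$.
\end{theoremone}

Hamilton's rigidity criterion for foliations requires tame homotopy operators in degree one for the complex $\Omega^\bullet(\F,\nu)$, where $\nu$ is the normal bundle with the Bott connection (see \cite[Appendix A.2]{Mar}). So we also obtain:

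\begin{corollary}
An expanding foliation of a closed manifold with $H^1(\F,\nu)=0$ is rigid.
\end{corollary}

For Theorem 2 we need estimates that persist when $\pi$ is perturbed, even to a bivector that is not Poisson. We therefore carry a parameter $w$ through the proof. In the Poisson case, $w\in\X^2(M)$ is arbitrary and
\[b_w:=[w,\cdot],\qquad d_w:=d+b_w=[\pi+w,\cdot],\qquad\rho_w:=w^\sharp.\]
For a general algebroid, take $w=0$ throughout. We use only two properties of $b_w$. The expression $b_wu$ is a bilinear differential operator in $(w,u)$ of total order one, and the principal symbol of $d_w$ is exterior multiplication by $i(\rho+\rho_w)^*\xi$. In general $d_w^2\neq0$.

\subsection{The codifferential}

Fix $a$, $Z$ and $G$ as in \eqref{E:exp}, and write $|\xi|^2=G(\xi)$. Choose metrics on $A$ and $V$, and identify $A^*$ with $A$. Let $\C:=\Omega^\bullet(A,V)$. Choose a metric connection $\nabla$ on $\Lambda^\bullet A^*\otimes V$ that preserves degrees, and put
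\[\Delta:=\Id+\nabla^*\nabla,\qquad (u,v)_s:=(\Delta^su,v)_{L^2},\qquad\|u\|_s^2:=(u,u)_s.\]
The completion of $\C$ for $\|\cdot\|_s$ is the Sobolev space $W^s$. The $C^k$-norm of $w$ is denoted by $|w|_k$.

Let $\Psi^k$ be the space of classical pseudodifferential operators of order $k$ on $\C$ that map real sections to real sections. Their principal symbols are the homogeneous symbols with $\overline{\sigma(\xi)}=\sigma(-\xi)$. We use the symbol calculus, the G\aa rding inequality and the index of elliptic complexes, for which see \cite[Chapters 18 and 19]{Hor}.

By Lemma \ref{L:inf}, the open cone
\[U:=\{\xi\in T^*_xM\setminus0\ :\ x\in M,\ (\Lie_ZG)(\xi)<0,\ a(x)\neq0\}\]
contains $\Sigma\setminus0$. Choose a smooth even function $\chi$ on $T^*M\setminus0$, homogeneous of degree zero, which vanishes near $\Sigma\setminus0$ and equals $1$ outside $U$. For nonzero $\xi\in T_x^*M$ define
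\[\Theta(\xi):=a(x)-i\,\chi(\xi)^2\,|\xi|^{-1}\rho^*\xi\ \in\ A_x\otimes\mathbb{C}.\]
This vector is never zero: its imaginary part is nonzero where $\chi\neq0$, and its real part is nonzero where $\chi=0$.

\begin{lemma}\label{L:delta}
There is an operator $\delta_1\in\Psi^0$ of degree $-1$, with principal symbol the contraction $\iota_\Theta$, such that $\delta_1^2=0$.
\end{lemma}

\begin{proof}
Let $\delta_0\in\Psi^0$ be any operator of degree $-1$ with this symbol. We have $\iota_\Theta^2=0$ and $\iota_\Theta\iota_\Theta^*+\iota_\Theta^*\iota_\Theta=|\Theta|^2$. So the symbol of $\delta_0\delta_0^*$ is $|\Theta|^2q_0$, where $q_0$ is the orthogonal projection onto $\im\iota_\Theta=\ker\iota_\Theta$. Let $c:=\min|\Theta|^2>0$.

For $z\notin\{0\}\cup[c,\infty)$ the operator $z-\delta_0\delta_0^*$ is elliptic. Hence the spectrum of the self-adjoint operator $\delta_0\delta_0^*$ on $L^2$ is discrete in $(0,c)$, and we can choose $\epsilon\in(0,c)$ outside it. Let $q$ be the spectral projection for $[\epsilon,\infty)$. It is a contour integral of inverses of invertible elliptic operators of order zero. Thus $q\in\Psi^0$, and the same contour integral shows that its symbol is $q_0$. Take $\delta_1:=q\,\delta_0(\Id-q)$.
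\end{proof}

The operator that plays the role of the Laplacian is
\[L_w:=d_w\delta_1+\delta_1d_w\in\Psi^1.\]
It preserves degrees, and its principal symbol is the scalar
\begin{equation}\label{E:symbol}
i\,\xi(Z+\rho_wa)+\chi^2\,|\xi|^{-1}\big(|\rho^*\xi|^2+\langle\rho_w^*\xi,\rho^*\xi\rangle\big).
\end{equation}

\subsection{The main inequality}

\begin{proposition}\label{P:main}
There are integers $k_0,m_0$, a number $\varepsilon>0$ and constants $C_m$ such that
\[(L_wu,u)_{2m}\ \geq\ \|u\|_{2m}^2-C_m(1+|w|_{2m+1})^2\,\|u\|_0^2\]
for all integers $m\geq m_0$, all $u\in\C$, and all $w$ with $|w|_{k_0}<\varepsilon$.
\end{proposition}

It is essential that $k_0$ and $\varepsilon$ do not depend on $m$. In the proof, $c$ and $C$ denote positive constants that are independent of $m$, $u$ and $w$.

\begin{proof}
\emph{Step 1: decomposition of $L_w$.} Let $Q\in\Psi^0$ have symbol $\chi$. On the support of $\chi$ we have $\rho^*\xi\neq0$. So there is a symmetric $R\in\Psi^1$ whose symbol is a positive scalar everywhere and equals $|\xi|^{-1}|\rho^*\xi|^2$ on that support. Let $R_w\in\Psi^1$ have symbol $|\xi|^{-1}\langle\rho_w^*\xi,\rho^*\xi\rangle$. We take it to be a finite sum of fixed operators multiplied by components of $w$. By \eqref{E:symbol},
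\begin{equation}\label{E:dec}
L_w=\nabla_{Z+\rho_wa}+Q^*(R+R_w)Q+B+B_w,
\end{equation}
where $B,B_w\in\Psi^0$ and $B_w$ is linear in $w$. Since $\Delta$ has scalar principal symbol, $\ad_\Delta=[\Delta,\cdot]$ maps $\Psi^k$ to $\Psi^{k+1}$.

Consider the three families of bounded operators
\[R_w:W^{1/2}\to W^{-1/2},\qquad B_w:W^0\to W^0,\qquad[\Delta,L_w-L_0]\Delta^{-1}:W^0\to W^0.\]
Each is linear in $w$, and depends continuously on $w\in\X^2(M)$ when applied to a fixed smooth section. By the closed graph theorem there is $k_0\geq2$ such that all three operator norms are at most $C|w|_{k_0}$.

\emph{Step 2: two inequalities that do not involve $m$.} We claim that for $|w|_{k_0}<\varepsilon$, with $\varepsilon\leq1$ small enough, and for all $v\in\C$,
\begin{align}
(L_wv,v)_0&\ \geq\ c\|Qv\|_{1/2}^2-C\|v\|_0^2,\label{E:A}\\
([\Delta,L_w]\Delta^{-1}v,v)_0&\ \geq\ c\|v\|_0^2-C\|Qv\|_0^2-C\|v\|_{-1}^2.\label{E:B}
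\end{align}
Inequality \eqref{E:A} follows from \eqref{E:dec}, the identity $(\nabla_Yv,v)_0=-\frac12((\operatorname{div}Y)v,v)_0$, the G\aa rding inequality for $R$ applied to $Qv$, and the bounds on $R_w$ and $B_w$.

For \eqref{E:B}, the third bound of Step 1 reduces us to $w=0$. The commutator $[\Delta,B]$ has order one, the commutator $[\Delta,Q^*RQ]$ is skew-symmetric, and $[\Delta,\nabla_Z]$ has principal symbol $-\Lie_ZG$. So the Hermitian part of the symbol of $[\Delta,L_0]\Delta^{-1}+CQ^*Q\in\Psi^0$ is
\[-\frac{\Lie_ZG}{G}+C\chi^2.\]
The first term is positive where $\chi=0$. By compactness of the unit cotangent bundle, the sum is positive everywhere for large $C$. The G\aa rding inequality now gives \eqref{E:B}.

\emph{Step 3: commuting with $\Delta^m$.} Put $v:=\Delta^mu$, so that $\|v\|_s=\|u\|_{2m+s}$. The binomial formula gives
\begin{equation}\label{E:binom}
\Delta^mL_wu=L_wv+m[\Delta,L_w]\Delta^{-1}v+E,\qquad E:=\sum_{j=2}^m\binom mj\ad_\Delta^j(L_w)\,\Delta^{m-j}u.
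\end{equation}
Since $\ad_\Delta$ is a derivation, $\ad_\Delta^j(L_w)$ is a linear combination of the products, in either order, of $\ad_\Delta^{j-l}(\delta_1)\in\Psi^{j-l}$ with $\ad_\Delta^l(d)+\ad_\Delta^l(b_w)$, for $0\leq l\leq j$. The last two are differential operators of order at most $l+1$. Moreover, $\ad^l_\Delta(b_w)$ has total order at most $2l+1$ in $w$ and its argument together.

Hence each term of $E$ is bounded in $W^0$ by a sum of products $(1+|w|_k)\|u\|_n$ with
\begin{align*}
n&\leq(j-l)+(l+1)+2(m-j)\leq2m-1,\\
k+n&\leq(j-l)+(2l+1)+2(m-j)\leq2m+1.
\end{align*}
By the interpolation inequalities and $|w|_2\leq1$,
\begin{equation}\label{E:rem}
\|E\|_0\leq C_m\sum_{n=0}^{2m-1}(1+|w|_{2m+1-n})\|u\|_n\leq C_m\big(\|u\|_{2m-1}+|w|_{2m+1}\|u\|_0\big).
\end{equation}

Pair \eqref{E:binom} with $v$, and use \eqref{E:A} and \eqref{E:B}:
\[(L_wu,u)_{2m}\geq(cm-C)\|v\|_0^2+\big(c\|Qv\|_{1/2}^2-Cm\|Qv\|_0^2\big)-Cm\|v\|_{-1}^2-\|E\|_0\|v\|_0.\]
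Interpolating $\|Qv\|_0$ between $\|Qv\|_{1/2}$ and $\|Qv\|_{-1}$, we see that the bracket is at least $-C_m\|v\|_{-1}^2$. Now insert \eqref{E:rem}, and interpolate $\|v\|_{-1}=\|u\|_{2m-1}$ between $\|u\|_{2m}$ and $\|u\|_0$. This gives
\[(L_wu,u)_{2m}\geq(cm-C-1)\|u\|_{2m}^2-C_m(1+|w|_{2m+1})^2\|u\|_0^2.\]
It remains to choose $m_0$ with $cm_0-C-1\geq1$.
\end{proof}

\subsection{Finite dimensionality}

We say that a linear operator on $\C$ has \emph{index zero} if its kernel and cokernel have the same finite dimension. This property is preserved by composition and by adding operators of finite rank.

Let $\Pi_\mu$ be the spectral projection of $\Delta$ for the eigenvalues $\leq\mu$. It has finite rank, takes values in $\C$, and is orthogonal for every $(\cdot,\cdot)_s$. We have $\|u\|_0^2\leq\|\Pi_\mu u\|_{2m}^2+\mu^{-2m}\|u\|_{2m}^2$. So for $m\geq m_0$ and $|w|_{k_0}<\varepsilon$, and for all $\mu$ larger than a number depending on $m$ and $w$, Proposition \ref{P:main} gives
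\begin{equation}\label{E:coercive}
\big((L_w+\mu\Pi_\mu)u,u\big)_{2m}\geq\tfrac12\|u\|_{2m}^2.
\end{equation}
By density, this holds for all $u\in W^{2m+1}$.

\begin{lemma}\label{L:index}
If $|w|_{k_0}<\varepsilon$, then $L_w:\C\to\C$ has index zero.
\end{lemma}

\begin{proof}
Write $T:=L_w+\mu\Pi_\mu$. We first show that if \eqref{E:coercive} holds and $f\in\C$, then $Tu=f$ has a solution in $W^{2m}$. For each $j$, the operator $\Pi_jT$ is invertible on the finite dimensional space $\im\Pi_j$, by \eqref{E:coercive}. The solutions $u_j\in\im\Pi_j$ of $\Pi_jTu_j=\Pi_jf$ satisfy $\|u_j\|_{2m}\leq2\|f\|_{2m}$. A weak limit of a subsequence solves $Tu=f$.

Next, suppose that $u\in W^{2m_0+1}$ and that $L_wu$ is smooth. We show that $u$ is smooth. Given $m>m_0$, choose $\mu$ so that \eqref{E:coercive} holds for both $m$ and $m_0$. Then $Tu$ is smooth, so $Tu=Tu'$ for some $u'\in W^{2m}$. By \eqref{E:coercive} for $m_0$, we have $u=u'$. Thus $u\in W^{2m}$ for all $m$.

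Finally, fix $\mu$ so that \eqref{E:coercive} holds for $m_0$ and $m_0+1$. By the two preceding paragraphs, $T:\C\to\C$ is bijective. It differs from $L_w$ by an operator of finite rank.
\end{proof}

\begin{lemma}\label{L:fitting}
There is a decomposition $\C=\C'\oplus\C''$ into closed graded subspaces, invariant under $d$ and $\delta_1$, such that $\C'$ is finite dimensional and $L_0$ is bijective on $\C''$.
\end{lemma}

\begin{proof}
The space $\ker L_0^j$ is finite dimensional, and $L_0$ is nilpotent on it, hence has trace zero there. Summing \eqref{E:coercive}, for $m=m_0$, over a $(\cdot,\cdot)_{2m_0}$-orthonormal basis of this space gives
\[\tfrac12\dim\ker L_0^j\leq\mu\operatorname{rank}\Pi_\mu.\]
The right side is independent of $j$, so the kernels stabilize. For large $j$ put $\C':=\ker L_0^j$ and $\C'':=\im L_0^j$. These intersect trivially. Since the powers of $L_0$ have index zero, $\C=\C'\oplus\C''$ and $L_0$ is bijective on $\C''$. The subspace $\C''$ is closed, being the image, of finite codimension, of a continuous map of Fr\'echet spaces. Finally, $L_0$ commutes with $d$ and $\delta_1$, because $d^2=\delta_1^2=0$.
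\end{proof}

We now correct $\delta_1$ on $\C'$. Choose an inner product on the finite dimensional complex $(\C',d)$ for which different degrees are orthogonal. Let $P'$ be the projection onto its harmonic elements, and let $h'$ be the usual homotopy operator, so that
\[dh'+h'd=\Id-P',\qquad h'h'=h'P'=P'h'=dP'=P'd=0.\]
With respect to $\C=\C'\oplus\C''$, define
\[\delta:=h'\oplus\delta_1,\qquad P:=P'\oplus0,\qquad\Box_w:=d_w\delta+\delta d_w+P.\]
Then $\delta-\delta_1$ and $P$ are continuous of finite rank, and
\begin{equation}\label{E:side}
\delta^2=\delta P=P\delta=dP=Pd=0.
\end{equation}
Moreover, $\Box_0=\Id\oplus L_0$ is bijective.

\subsection{Tameness of the inverses}

\begin{proposition}\label{P:inverse}
For all $w$ in a neighborhood of $0$, the operator $\Box_w$ is bijective on $\C$, and the map $(w,f)\mapsto\Box_w^{-1}f$ is smooth tame.
\end{proposition}

\begin{proof}
Put $F:=\delta-\delta_1$. Since $F$ and $P$ are continuous of finite rank, there is $k\geq1$ such that $\|Fu\|_n+\|Pu\|_n\leq C_n\|u\|_{k-1}$ for all $n$. In particular $\delta$ and $P$ are tame, so $(w,u)\mapsto\Box_wu$ is smooth tame. The operator $\Box_w-L_w=d_wF+Fd_w+P$ has finite rank, and
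\[\|(\Box_w-L_w)u\|_n\leq C_n(1+|w|_{n+1})\|u\|_k\qquad(n\geq k).\]
Together with Proposition \ref{P:main}, this gives
\begin{equation}\label{E:apriori}
\|u\|_{2m}\leq\|\Box_wu\|_{2m}+C_m(1+|w|_{2m+1})\|u\|_k
\end{equation}
for all $m\geq\max(m_0,k)$ and $|w|_{k_0}<\varepsilon$.

By the open mapping theorem $\Box_0^{-1}$ is continuous. So there is $m_1\geq\max(m_0,k)$ with
\[\|u\|_k\leq C\|\Box_0u\|_{2m_1-1}\leq C\|\Box_wu\|_{2m_1}+C|w|_{2m_1}\|u\|_{2m_1}.\]
Estimate the last norm by \eqref{E:apriori}. If $|w|_{2m_1+1}$ is small enough, the resulting multiple of $\|u\|_k$ can be absorbed, and
\[\|u\|_k\leq C\|\Box_wu\|_{2m_1}.\]
Hence $\Box_w$ is injective. It has index zero by Lemma \ref{L:index}, so it is bijective. Inserting the last inequality in \eqref{E:apriori} gives the tame estimates
\[\|\Box_w^{-1}f\|_{2m}\leq\|f\|_{2m}+C_m(1+|w|_{2m+1})\|f\|_{2m_1}\qquad(m\geq m_1).\]
These estimates and the identity $\Box_w^{-1}-\Box_{w'}^{-1}=\Box_w^{-1}(\Box_{w'}-\Box_w)\Box_{w'}^{-1}$ imply continuity in $(w,f)$. Now apply (H1).
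\end{proof}

\subsection{Proof of Theorem 1}

By \eqref{E:side}, $\Box_0$ commutes with $d$, $\delta$ and $P$, and $\Box_0P=P$. So the tame operator $h:=\delta\,\Box_0^{-1}$ satisfies
\[dh+hd=(\Box_0-P)\Box_0^{-1}=\Id-P.\]
It follows that $H^\bullet(A,V)\cong\im P$, which is finite dimensional.

It remains to compute the Euler characteristic. The operator $L_0=d\delta_1+\delta_1d$ is bijective on $\C''$, so $\C''$ is acyclic both for $d$ and for $\delta_1$. Hence the complexes $(\C,d)$ and $(\C,\delta_1)$ have the same Euler characteristic, namely that of the graded space $\C'$. The complex $(\C,\delta_1)$ is elliptic, because $\Theta$ is nowhere zero. So its Euler characteristic is the index of $\delta_1+\delta_1^*:\C^{\rm even}\to\C^{\rm odd}$.

If the anchor is nowhere surjective, then $a$ is nowhere zero by Lemma \ref{L:inf}. Scaling the imaginary part of $\Theta$ to zero then deforms the symbol of $\delta_1+\delta_1^*$, through invertible symbols, to the bundle isomorphism $\iota_a+\iota_a^*$. So the index is zero.\qed

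\section{Proof of Theorem 2}

Take $\C=\X^\bullet(M)$ and $d=d_\pi$, and let $\delta$, $P$, $h$ and $\Box_w$ be as above. Put
\[\mathcal H^k:=P(\X^k(M))\cong H^k_\pi(M),\qquad\mathcal B^k:=\delta(\X^{k+1}(M)).\]
By \eqref{E:side}, we have $\delta\,\Box_w=\delta d_w\delta=\Box_w\delta$ for every $w$. Therefore, for small $w$,
\begin{equation}\label{E:onB}
\Box_w\text{ and }\Box_w^{-1}\text{ preserve }\mathcal B^k,\quad\text{and}\quad\Box_w=\delta d_w\text{ on }\mathcal B^k.
\end{equation}
In particular $hd=\Box_0^{-1}\delta d$ is a tame projection onto $\mathcal B^k$, so $\mathcal B^k$ is a tame space. If $\delta u=0$, then $hu=0$ and $u=hdu+Pu$. Thus
\[\ker\delta\cap\X^k(M)=\mathcal B^k\oplus\mathcal H^k.\]
The bivector $\pi+w$ is Poisson if and only if
\[J(w):=\tfrac12[\pi+w,\pi+w]=dw+\tfrac12[w,w]\]
vanishes. The derivative of $J$ at $w$ is $d_w$, and the graded Jacobi identity gives $d_wJ(w)=0$ for all $w$.

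\subsection*{Step 1: The family}

Consider the smooth tame map
\[\Phi:\mathcal B^2\times\mathcal H^2\to\mathcal B^2\times\mathcal H^2,\qquad\Phi(\beta,\alpha):=\big(\delta J(\beta+\alpha),\alpha\big).\]
By \eqref{E:onB}, its derivative at $(\beta,\alpha)$ is
\[(\dot\beta,\dot\alpha)\mapsto(\Box_w\dot\beta+\delta d_w\dot\alpha,\ \dot\alpha),\qquad w=\beta+\alpha.\]
Near the origin this has a smooth tame family of inverses, by Proposition \ref{P:inverse}. By (H2), $\Phi$ is a local diffeomorphism at the origin. For $\alpha$ in a small neighborhood $O\subset\mathcal H^2$ of $0$, define
\[(\beta(\alpha),\alpha):=\Phi^{-1}(0,\alpha),\qquad w(\alpha):=\alpha+\beta(\alpha),\qquad\pi_\alpha:=\pi+w(\alpha).\]
Then $\beta(0)=0$. Also $D\beta(0)=0$, because $d$ vanishes on $\mathcal H^2$. This proves (a). Local injectivity of $\Phi$ gives:
\begin{equation}\label{E:unique}
\text{if $w$ is near $0$, $\ \delta w=0$ and $\delta J(w)=0$, then $w=w(Pw)$.}
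\end{equation}

\subsection*{Step 2: The obstruction}

Define $\kappa(\alpha):=PJ(w(\alpha))$. Since $Pd=0$,
\[\kappa(\alpha)=\tfrac12P[w(\alpha),w(\alpha)]=\tfrac12P[\alpha,\alpha]+O(|\alpha|^3).\]
For $w=w(\alpha)$ we have $\delta J(w)=0$ and $d_wJ(w)=0$, and so $\Box_wJ(w)=\kappa(\alpha)$. Since $\Box_w$ is injective, $J(w)=0$ if and only if $\kappa(\alpha)=0$. This proves (b).

\subsection*{Step 3: Completeness}

Near $(\Id,\pi)$, consider the smooth tame map
\[\Xi:\Diff(M)\times\X^2(M)\to\mathcal B^1\times\X^2(M),\qquad\Xi(\varphi,\sigma):=\big(\delta(\varphi^*\sigma-\pi),\ \sigma\big).\]
Write tangent vectors to $\Diff(M)$ at $\varphi$ in the form $d\varphi\circ X$ with $X\in\X^1(M)$, and put $w:=\varphi^*\sigma-\pi$. The derivative of $\varphi^*\sigma$ in this direction is $\Lie_X(\pi+w)=-d_wX$. Hence
\[D\Xi(\varphi,\sigma)(X,\dot\sigma)=\big(\delta(\varphi^*\dot\sigma)-\delta d_wX,\ \dot\sigma\big).\]
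By \eqref{E:onB} and Proposition \ref{P:inverse}, a smooth tame family of right inverses is
\[(Y,\dot\sigma)\mapsto\big(\Box_w^{-1}(\delta(\varphi^*\dot\sigma)-Y),\ \dot\sigma\big).\]
By (H3), applied in a chart of $\Diff(M)$, the map $\Xi$ has a smooth local right inverse through $(\Id,\pi)$. Evaluating it at $(0,\sigma)$, we obtain a smooth map $\sigma\mapsto\varphi_\sigma$ on a neighborhood $\mathcal W$ of $\pi$, with $\varphi_\pi=\Id$ and $\delta(\varphi_\sigma^*\sigma-\pi)=0$. Put $\alpha(\sigma):=P(\varphi_\sigma^*\sigma-\pi)$.

Shrink $\mathcal W$ so that $\alpha(\sigma)\in O$ and \eqref{E:unique} applies to $w=\varphi_\sigma^*\sigma-\pi$. Every neighborhood in the $C^\infty$-topology contains a $C^p$-open neighborhood for some $p$, so we may take $\mathcal W$ to be $C^p$-open. If $\sigma\in\mathcal W$ is Poisson, then $J(w)=0$, and \eqref{E:unique} gives $\varphi_\sigma^*\sigma=\pi_{\alpha(\sigma)}$. This proves (c).\qed

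\section{Proof of Theorem 3}

By Theorem 2, it suffices to construct the structures in (a), (b) and (c), and to treat surfaces. Indeed, part (a) with $r=1$ covers all dimensions $\geq3$, and in dimension $\leq1$ the only bivector is zero.

For the regular examples we use the following standard splitting.

\begin{lemma}\label{L:split}
Let $\F$ be a foliation with normal bundle $\nu$, and let $\Omega$ be a closed two-form with $TM=T\F\oplus\ker\Omega$. The Poisson structure $\pi$ with foliation $\F$ and leafwise symplectic form $\Omega_{|\F}$ satisfies
\[H^k_\pi(M)\cong\bigoplus_{p+q=k}H^p(\F,\Lambda^q\nu).\]
\end{lemma}

\begin{proof}
Identify $\nu$ with $\ker\Omega$. The dual of the anchor induces a chain map $\rho^*:\Omega^\bullet(\F)\to\X^\bullet(M)$, and $\gamma\otimes Y\mapsto\rho^*\gamma\wedge Y$ is an isomorphism $\Omega^\bullet(\F,\Lambda^\bullet\nu)\to\X^\bullet(M)$. The distributions $T\F$ and $\ker\Omega$ are integrable and complementary. So there are local coordinates $(x,y)$ in which they are spanned by the $\partial_{x_i}$ and the $\partial_{y_j}$, respectively. In these coordinates $\Omega$, hence also $\pi$, does not depend on $y$. Thus the $\partial_{y_j}$ are $d_\pi$-closed, and they are parallel for the Bott connection. It follows that the isomorphism is a chain map.
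\end{proof}

\subsection{Nilmanifold bundles: proof of part (a)}

\subsubsection*{The construction}

By Rouch\'e's theorem, the polynomial $x^n-3x^{n-1}-1$ has $n-1$ roots in the open unit disc. The remaining root $\lambda$ is real and greater than $1$. The polynomial is irreducible, because a proper monic integer factor not vanishing at $\lambda$ would have a nonzero constant term of modulus less than $1$. So $\mathcal O:=\Z[\lambda]$ has rank $n$, and $\lambda$ is a unit of $\mathcal O$. As a ring,
\[\mathcal O_\R:=\mathcal O\otimes\R=\R\times\mathcal O^-,\]
where multiplication by $\lambda$ is the scalar $\lambda$ on the first factor, and has only eigenvalues of modulus less than $1$ on $\mathcal O^-$.

For a commutative ring $S$, let $\mathrm{Heis}(S)$ be the set $S^{r-1}\times S^{r-1}\times S$ with the product
\[(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').\]
Then $\mathsf N:=\mathrm{Heis}(\mathcal O_\R)$ is the product of $\mathrm{Heis}(\R)$ and $\mathrm{Heis}(\mathcal O^-)$. Denote the Lie algebras of these two factors by $\mathfrak n^+$ and $\mathfrak n^-$. The subgroup $\Gamma:=\mathrm{Heis}(\mathcal O)$ is a cocompact lattice, and it is preserved by the automorphism $\psi(x,y,z):=(\lambda x,\lambda y,\lambda^2z)$. Let
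\[M:=(\Gamma\backslash\mathsf N\times\R)\big/\big((g,t)\sim(\psi g,t-1)\big).\]
This is a closed manifold of dimension $n(2r-1)+1$.

Let $\F$ be the foliation spanned by $\partial_t$ and the left invariant distribution $\mathfrak n^+$. Let $\zeta$ be the pullback to $\mathsf N$ of the left invariant contact form $dz-x\cdot dy$ on $\mathrm{Heis}(\R)$. Since $\psi^*\zeta=\lambda^2\zeta$, the form $\Omega:=d(\lambda^{2t}\zeta)$ descends to $M$. It is nondegenerate on $T\F$, and its kernel is the left invariant distribution $\mathfrak n^-$. We obtain a Poisson structure $\pi$ of rank $2r$ to which Lemma \ref{L:split} applies.

For an integer $k$, the time-$k$ flow of $-\partial_t$ sends $(g,t)$ to $(\psi^{-k}g,t)$. It acts on $\nu\cong\mathfrak n^-$ by $\psi^{-k}$, which expands for large $k$. So $\pi$ is expanding.

\subsubsection*{The cohomology}

Fix $q$, and let $\C_0:=\Omega^\bullet(\F,\Lambda^q\nu)$. The vector fields
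\[V_1=\lambda^{-2t}\partial_z,\qquad V_{1+j}=\lambda^{-t}\partial_{x_j},\qquad V_{r+j}=\lambda^{-t}(\partial_{y_j}+x_j\partial_z)\qquad(1\leq j<r),\]
formed with the coordinates of $\mathrm{Heis}(\R)$, descend to $M$. Together with $\partial_t$ they form a frame of $T\F$ with constant structure coefficients, and each $\ad V_j$ is nilpotent. We write elements of $\C_0$ in the dual frame and in a left invariant frame of $\Lambda^q\mathfrak n^-$, which is parallel for the Bott connection. The coefficients are then functions on $\Gamma\backslash\mathsf N\times\R$.

Order the $\mathcal O_\R$-valued coordinates of $\mathsf N$ as $z,x_1,\dots,x_{r-1},y_1,\dots,y_{r-1}$. Let $\C_j\subset\C_0$ be the subcomplex of elements whose coefficients are independent of the first $j$ of them. The coefficients of an element of $\C_{j-1}$ are $\mathcal O$-periodic in the $j$-th coordinate. Averaging over the torus $\mathcal O_\R/\mathcal O$ in this coordinate is a chain projection $\C_{j-1}\to\C_j$. We claim that its kernel is acyclic.

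The contraction with $V_j$ preserves this kernel, so it suffices to show that $d\iota_{V_j}+\iota_{V_j}d$ is invertible on it. This operator is the sum of $V_j$, acting on the coefficients, and a commuting constant nilpotent matrix. So it suffices to invert $V_j$ on functions with zero average.

The characters of $\mathcal O_\R/\mathcal O$ are $x\mapsto\exp(2\pi i\operatorname{Tr}(\beta x))$, where $\beta$ runs through the lattice in $\mathbb Q(\lambda)\subset\R$ that is dual to $\mathcal O$ for the trace form. On such a character, $V_j$ acts by $2\pi i\beta$ times $\lambda^{-t}$ or $\lambda^{-2t}$. The field norms of the nonzero elements of the dual lattice are rational numbers with bounded denominators. Therefore $|\beta|\geq c\|\beta\|^{1-n}$ for $\beta\neq0$, where $\|\cdot\|$ is a norm on $\mathcal O_\R$. So $V_j$ can be inverted by Fourier series, smoothly in all variables. The solution with zero average is unique, so it is compatible with the identification defining $M$. This proves the claim.

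Thus $\C_0$ has the same cohomology as $\C_{2r-1}$, where the coefficients depend only on $t$. In left invariant frames, $\C_{2r-1}$ is a double complex. Its $p$-th row is the de Rham complex of the circle with values in the flat bundle with fiber $\Lambda^p(\mathfrak n^+)^*\otimes\Lambda^q\mathfrak n^-$ and monodromy induced by $\psi$. On both $(\mathfrak n^+)^*$ and $\mathfrak n^-$, all eigenvalues of this action have modulus less than $1$. So the row is acyclic unless $p=q=0$, in which case it is $\Omega^\bullet(S^1)$. By Lemma \ref{L:split}, $H^\bullet_\pi(M)\cong H^\bullet(S^1)$.\qed

\subsection{Triangle groups: proof of part (b)}

Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be a cocompact triangle group, so that the quotient of the upper half-plane by $\Gamma$ is a sphere with three cone points. The closed manifold $N=\Gamma\backslash\mathrm{PSL}_2(\R)$ is Seifert fibered over this sphere with nonzero Euler number. Hence
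\begin{equation}\label{E:QHS}
H^1(N;\R)=H^2(N;\R)=0.
\end{equation}
For the orders $(2,3,7)$, $N$ is the integral homology sphere $\Sigma(2,3,7)$ \cite{Mil}.

The matrices
\[e_0=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e_1=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad e_2=\begin{pmatrix}0&1\\0&0\end{pmatrix}\]
define left invariant, divergence-free vector fields on $N$, with dual coframe $\theta_0,\theta_1,\theta_2$. They satisfy
\begin{gather*}
[e_0,e_1]=-e_1,\qquad[e_0,e_2]=e_2,\qquad[e_1,e_2]=-2e_0,\\
d\theta_0=2\theta_1\wedge\theta_2,\qquad d\theta_1=\theta_0\wedge\theta_1,\qquad d\theta_2=-\theta_0\wedge\theta_2.
\end{gather*}
Let $\pi:=e_0\wedge e_1$. Its foliation $\F$ is tangent to $\ker\theta_2$. Condition \eqref{E:exp} holds for $Z=-e_0$ and $G=e_0^2+e_1^2+e_2^2$, because $\Lie_ZG=2e_1^2-2e_2^2$.

Trivializing $\nu$ by $e_2$, we identify $\Omega^\bullet(\F,\nu^{\otimes n})$ with the complex
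\[\K_n:=\big(\Omega^\bullet(\F),\ d_n\big),\qquad d_n:=d_\F+n\,\theta_0\wedge.\]
By Lemma \ref{L:split}, applied to $\pm d\theta_1$, we have $H^2_\pi(N)\cong H^2(\K_0)\oplus H^1(\K_1)$. So part (b) follows from the next lemma. Its proof uses the standard description of horocycle-invariant distributions by raising and lowering operators; compare \cite{FF,GHW,MT}.

\begin{lemma}\label{L:sl2}
We have $H^0(\K_n)=0$ for $n\geq1$, and $H^2(\K_0)=H^2(\K_1)=H^1(\K_1)=0$.
\end{lemma}

\begin{proof}
If $d_nf=0$, then $e_0f=-nf$. For $n\geq1$, evaluating at the extrema of $f$ gives $f=0$.

Now let $n\in\{0,1\}$ and $\ell:=n+1$. We have
\[d_n(f\theta_0+g\theta_1)=\big((e_0+\ell)g-e_1f\big)\,\theta_0\wedge\theta_1.\]
By Theorem 1, the image of this map has finite codimension, so it is closed. By the Hahn--Banach theorem, $H^2(\K_n)=0$ will follow if every real distribution $u$ on $N$ with
\begin{equation}\label{E:dist}
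e_1u=0,\qquad e_0u=\ell u
\end{equation}
is zero. Put $Y:=\frac12(e_2-e_1)$ and $\eta_\pm:=e_0\pm\frac i2(e_1+e_2)$. The flow of $Y$ has period $2\pi$, and $[Y,\eta_\pm]=\pm i\eta_\pm$. Expand $u=\sum_{k\in\Z}u_k$ with $Yu_k=iku_k$. By \eqref{E:dist} we have $\eta_\pm u=(\ell\pm iY)u$, that is,
\begin{equation}\label{E:ladder}
\eta_+u_{k-1}=(\ell-k)u_k,\qquad\eta_-u_{k+1}=(\ell+k)u_k.
\end{equation}
In particular $\eta_+u_{\ell-1}=0$. The operators $Y$ and $\eta_+$ form an elliptic system, so $u_{\ell-1}$ is smooth. The formal adjoint of $\eta_-$ is $-\eta_+$, and therefore
\[(2\ell-1)\|u_{\ell-1}\|_{L^2}^2=(\eta_-u_\ell,u_{\ell-1})=-(u_\ell,\eta_+u_{\ell-1})=0.\]
Thus $\eta_-u_\ell=0$ and $Yu_\ell=i\ell u_\ell$. These equations say that $u_\ell(g)=f(g(i))\,g'(i)^\ell$, where $f(z)\,dz^\ell$ is a $\Gamma$-invariant holomorphic differential on the upper half-plane.

Such a differential descends to a meromorphic $\ell$-differential on the sphere, with poles only at the three cone points, each of order at most $\ell-1$. A nonzero $\ell$-differential on the sphere has at least $2\ell$ poles, counted with multiplicity, and $3(\ell-1)<2\ell$ for $\ell\leq2$. Hence $u_\ell=0$. The first relation in \eqref{E:ladder} now gives $u_k=0$ for $k>\ell$, and the second gives $u_k=0$ for $0\leq k<\ell$. Since $u$ is real, $u=0$.

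We have shown that $H^0(\K_1)=H^2(\K_1)=0$. The Euler characteristic of $\K_1$ vanishes by Theorem 1, so also $H^1(\K_1)=0$.
\end{proof}

\subsection{A generically symplectic example: proof of part (c)}

\subsubsection*{The construction}

Let $M:=N\times\R P^1$, and let $p$ be the affine coordinate on $\R\subset\R P^1$. On $N\times\R$ consider the symplectic form
\[\omega:=d(\theta_1+p\,\theta_2)=\theta_0\wedge\theta_1+(dp-p\,\theta_0)\wedge\theta_2.\]
Up to sign, its inverse is
\[\pi:=e\wedge e_1+\partial_p\wedge e_2,\qquad e:=e_0+p\,\partial_p.\]
In the coordinate $s=1/p$ we have
\[e=e_0-s\,\partial_s,\qquad\pi=e\wedge e_1-s^2\partial_s\wedge e_2.\]
So $\pi$ extends to a smooth Poisson structure on $M$, which has rank two along $\{s=0\}\cong N$.

Near this hypersurface, $e,e_1,\partial_s,e_2$ is a frame with $[e,e_1]=-e_1$, $[e,\partial_s]=\partial_s$ and $[e,e_2]=e_2$. Let $G$ be a metric that equals the sum of the squares of these fields near $s=0$, and let $Z:=\pi^\sharp\theta_1=-e$. Near $s=0$,
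\[\Lie_ZG=2e_1^2-2\partial_s^2-2e_2^2.\]
The nonzero elements of $\ker\pi^\sharp$ lie over $s=0$ and annihilate $e$ and $e_1$. So \eqref{E:exp} holds, and $\pi$ is expanding.

\subsubsection*{The cohomology}

Over $N\times\R$, the form $\omega$ identifies the Poisson complex with the de Rham complex. Hence it identifies $\X^\bullet(M)$ with a subcomplex $\mathcal D\subset\Omega^\bullet(N\times\R)$, which we now describe. Put
\[\tau:=\frac{ds}{s}+\theta_0,\qquad\text{so that}\qquad\omega=\theta_0\wedge\theta_1-s^{-1}\tau\wedge\theta_2.\]
Contracting $\omega$ with the frame $e,e_1,\partial_s,e_2$, we see that $\mathcal D$ consists of the forms which, near $s=0$, are combinations with smooth coefficients of exterior products of
\[\theta_0,\qquad\theta_1,\qquad s^{-1}\tau,\qquad s^{-2}\theta_2.\]

Call a form \emph{logarithmic} if near $s=0$ it is a combination with smooth coefficients of exterior products of $\theta_0,\theta_1,\theta_2,\tau$. Let $\mathcal D_j$ consist of the $\beta\in\mathcal D$ for which $s^j\beta$ is logarithmic near $s=0$. These are subcomplexes, and
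\[\mathcal D_0\subset\mathcal D_1\subset\mathcal D_2\subset\mathcal D_3=\mathcal D.\]
It suffices to show that $H^2$ vanishes for $\mathcal D_0$ and for the three successive quotients.

The complex $\mathcal D_0$ consists of all logarithmic forms. By the theorem of Mazzeo and Melrose (\cite[Proposition 2.49]{Mel}; see also \cite{MO}), its cohomology in degree $k$ is $H^k(M)\oplus H^{k-1}(N)$. For $k=2$ this vanishes by \eqref{E:QHS}.

For $j\geq1$, the elements of $\mathcal D_j/\mathcal D_{j-1}$ are uniquely sums of classes of the following forms, where $\gamma\in C^\infty(N)\otimes\Lambda(\theta_0,\theta_1)\cong\Omega^\bullet(\F)$:
\[s^{-j}\tau\wedge\gamma\quad(j=1),\qquad s^{-j}\theta_2\wedge\gamma\quad(j=1,2),\qquad s^{-j}\tau\wedge\theta_2\wedge\gamma\quad(j=1,2,3).\]
From $d(s^{-j})=j\,s^{-j}(\theta_0-\tau)$, $d\tau=2\theta_1\wedge\theta_2$ and $d\theta_2=-\theta_0\wedge\theta_2$ we get
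\begin{align*}
d(s^{-j}\tau\wedge\theta_2\wedge\gamma)&=s^{-j}\tau\wedge\theta_2\wedge d_{j-1}\gamma,\\
d(s^{-j}\theta_2\wedge\gamma)&=-s^{-j}\theta_2\wedge d_{j-1}\gamma-j\,s^{-j}\tau\wedge\theta_2\wedge\gamma,\\
d(s^{-j}\tau\wedge\gamma)&\equiv-s^{-j}\tau\wedge d_j\gamma\pmod{\theta_2}.
\end{align*}
These formulas and Lemma \ref{L:sl2} give the following.
\begin{itemize}
\item The quotient $\mathcal D_3/\mathcal D_2$ is $\K_2$ shifted by two. Its second cohomology is $H^0(\K_2)=0$.
\item The quotient $\mathcal D_2/\mathcal D_1$ is the cone of an isomorphism, so it is acyclic.
\item In $\mathcal D_1/\mathcal D_0$, the multiples of $\theta_2$ form an acyclic subcomplex, for the same reason. The quotient by this subcomplex is $\K_1$ shifted by one. So $H^2(\mathcal D_1/\mathcal D_0)\cong H^1(\K_1)=0$.
\end{itemize}
Hence $H^2_\pi(M)\cong H^2(\mathcal D)=0$.\qed

\subsection{The case of surfaces}

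On a closed surface every bivector $\pi$ is Poisson, and every bivector is a $d_\pi$-cocycle.

Suppose first that $\pi$ vanishes at some point $x$ together with its first derivatives. Then every coboundary $\Lie_X\pi$ vanishes at $x$, so $H^2_\pi(M)\neq0$. Moreover, $\pi$ is a $C^\infty$-limit of bivectors that are transverse to the zero section, and these are not isomorphic to $\pi$.

Otherwise $\pi$ is transverse to the zero section. If it has no zeros, let $I(\pi)$ be the total symplectic area. If it has zeros, they form finitely many circles. Along these the modular vector field is tangent, nowhere zero, and independent of the density used to define it \cite{Rad}. In this case let $I(\pi)$ be the sum of its periods. In both cases $I(\pi)$ is a positive number, invariant under diffeomorphisms, and $I(c\pi)=I(\pi)/c$ for $c>0$. So $c\pi$ is not isomorphic to $\pi$ for positive $c\neq1$, and $\pi$ is not rigid. Also $[\pi]\neq0$ in $H^2_\pi(M)$, since the flow of a vector field $X$ with $\Lie_X\pi=\pi$ would provide such isomorphisms. This finishes the proof of Theorem 3.\qed

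\end{document}
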